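# Every countable tame refinement monoid is realized by a von Neumann regular algebra

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a ring $R$, let $\mathcal V(R)$ be the monoid of equivalence classes of idempotent matrices over $R$. If $R$ is (von Neumann) regular, then $\mathcal V(R)$ is a conical refinement monoid. Goodearl's realization problem asks which such monoids occur.

**Known results.** Ara, Goodearl and Pardo [AGP, Theorem 8.4] proved that every countable abelian group $G$ is $K_0$ of a purely infinite simple regular algebra over any field. Equivalently, they realized the monoid $G\sqcup\{0\}$. Countable dimension monoids are realized by ultramatricial algebras (Elliott; [EHS]). Later results, all over arbitrary fields, realize the following classes.

- Monoids of row-finite graphs (Ara–Brustenga [AB]).
- Finitely generated conical refinement monoids (Ara–Bosa–Pardo [ABP]).
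- Countable *super adaptable* monoids (Ara–Bosa–Cantier–Pardo–Vilalta [ABCPV], 2026). These form a subclass of the primely generated monoids. They are the limits of sequences of finitely generated conical refinement monoids along "free-injective" maps.

All these monoids are *tame*, that is, direct limits of finitely generated conical refinement monoids [AG15]. The realization of all countable tame monoids is proposed as an open problem in the introduction of [ABP].

Refinement monoids that are not tame are called *wild*. Particular wild monoids are realized in [AG17] and [Ru]. Goodearl [G95] embedded every countable torsion abelian group in $K_0$ of a simple unit-regular algebra over any countable field.

**New results.** We solve the tame problem, and the proof covers a larger class. Say that a conical refinement monoid has *finite type* if it has a finite chain of order-ideals, from $0$ to the whole monoid, in which each factor is $\mathbb N=\{0,1,2,\dots\}$ or $G\sqcup\{0\}$ with $G$ a finitely generated abelian group.

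**Theorem A.** *Let $k$ be any field and let $M$ be a countable monoid that is a direct limit of monoids of finite type. Then $M\cong\mathcal V(R)$ for a regular $k$-algebra $R$. If $u$ is an order-unit of $M$, then $R$ can be chosen unital with $[R]\mapsto u$. In particular, this holds for every countable tame conical refinement monoid.*

Theorem A contains the realization theorems of [AGP], [ABP] and [ABCPV] just described. It also realizes every countable primely generated conical refinement monoid, and every countable conical refinement monoid satisfying $2x\le x$ for all $x$, since these are tame by [AP] and [PW]. It includes wild monoids as well (see §2).

Countability cannot be dropped, because Wehrung's non-realizable monoid of size $\aleph_2$ [W] is tame. Some hypothesis beyond countability is also needed, because [AG17] gives a countable conical refinement monoid that is not realizable over any uncountable field.

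The method gives two further extensions of [AGP] within the class of simple rings.

**Theorem B.** *Let $k$ be a countable field. Let $\pi:G\to D$ be a surjection from a countable abelian group onto a noncyclic simple dimension group. Put $G^+=\{0\}\cup\{g:\pi(g)>0\}$ and let $0\ne u\in G^+$. Then there is a simple unit-regular $k$-algebra $R$ with $(K_0(R),K_0(R)^+,[R])\cong(G,G^+,u)$.*

This covers every countable simple Riesz group $G\ne0,\mathbb Z$ that is strictly unperforated, meaning that $ng>0$ with $n\geq1$ implies $g>0$. For such a group, take $D$ to be $G$ modulo torsion. Thus the whole ordered group is prescribed, whereas [G95] prescribes a torsion subgroup.

**Theorem C.** *For every field $k$, every abelian group $G$ of any cardinality and every $u\in G$, there is a unital purely infinite simple regular $k$-algebra $R$ with $(K_0(R),[R])\cong(G,u)$.*

All monoids realized here are separative. We do not settle the general countable realization problem or the separativity problem.

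**Method and credits.** We build regular algebras by attaching two kinds of elementary "cells". The main step, Theorem 5.3, lifts an *arbitrary* homomorphism between the monoids of two such algebras, after enlarging the target without changing its monoid.

Adjoining a new transcendental at each stage is an idea from [AGP, §8]. Pullbacks of Toeplitz-type algebras were used for realization in [A] and [ABP]. Our manipulation of operators modulo finite rank is modelled on the Brown–Douglas–Fillmore theory of extensions. Section 7 uses finite-dimensional approximation over countable fields, in the spirit of Chuang–Lee and [G95], and an algebraic form of Blackadar and Kirchberg's generalized inductive limits.

## 2. Monoids

Monoids are commutative, and $a\le b$ means $a+c=b$ for some $c$. "Ideal" of a monoid means order-ideal. We write $\langle a\rangle$ for the ideal generated by $a$ and $G(N)$ for the Grothendieck group of $N$. We use four standard facts.

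**(F1)** Regularity passes to corners, matrix rings, quotients, direct limits and extensions [G, Chapter 1]. If $\mathfrak a$ is an ideal of a regular ring $R$, then $\mathcal V(\mathfrak a)$ is an ideal of $\mathcal V(R)$ with quotient $\mathcal V(R/\mathfrak a)$ [AGOP, §1].

**(F2)** The ideals of a refinement monoid form a distributive lattice under sum and intersection. Homomorphisms defined on finitely many ideals, and agreeing on pairwise intersections, extend uniquely to the sum. (For two ideals, refine an equality $x+x'=y+y'$. Then use distributivity.) In particular $(I+I')/I'\cong I/(I\cap I')$.

**(F3)** A monoid is *separative* if $2a=a+b=2b$ implies $a=b$. Equivalently, $a+c=b+c$ with $c\in\langle a\rangle\cap\langle b\rangle$ implies $a=b$. A refinement monoid is separative if some ideal and the quotient by it are separative [AGOP, Lemma 2.1 and §4].

**(F4)** Let $R_0$ be a finite product of fields that is a unital subring of $R_1$ and of $R_2$. Then $\mathcal V(R_1\sqcup_{R_0}R_2)$ is the pushout of $\mathcal V(R_1)$ and $\mathcal V(R_2)$ over $\mathcal V(R_0)$ (Bergman [Be, §2]).

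It follows that a monoid of finite type is separative and has finitely many ideals. Each ideal has finite type and is of the form $\langle a\rangle$. Its Grothendieck group is finitely generated, by induction using the exact sequence $G(J)\to G(I)\to G(I/J)\to0$.

Every finitely generated conical refinement monoid has finite type. Indeed, it has finitely many ideals, all finitely generated as monoids, so it suffices to treat the simple case. By [Br, Corollary 6.8] there is a prime element $p$, and simplicity gives $p\le y$ for all $y\ne0$. If $p$ is an atom, refinement shows that the monoid is $\mathbb N$. Otherwise $2p\le p$. Then $y'+p\le p\le y$ for all nonzero $y,y'$, so the nonzero elements form a group.

We use two ways of adjoining *new generators* to a monoid $N$.

- For an ideal $J$ and a subgroup $H\le G(J)$, the monoid $N[J,H]$ has new generators $p_g$, for $g\in G(J)/H$, and relations
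$$p_g+b=p_{g+b}\qquad(b\in J).$$
Writing $g=b-b'$, these relations give
$$p_g+p_h=p_{-b'}+b+p_{h-b'}+b'=p_0+p_{g+h}.\tag{1}$$
- For $a\in N$, the monoid $N[a]_\infty$ has new generators $z_n$, for $n\in\mathbb Z$, and relations
$$z_n+z_m=z_{n+m},\qquad z_n+a=z_{n+1}.$$

For example, $\mathbb N^2[\mathbb N^2,\mathbb Z(2,-2)]$ has finite type by §3. It satisfies $2p_0=2p_{(1,-1)}$ but $p_0\not\le p_{(1,-1)}$. It is therefore wild, since tame monoids are unperforated [AG15].

**Lemma 2.1.** *Two homomorphisms from $N[J,H]$, respectively $N[a]_\infty$, to a separative monoid are equal if they agree on $N$ and on $q=p_0$, respectively $q=z_0$.*

*Proof.* Each new generator $y$ satisfies $y+b'=q+b$ for some $b,b'\in N$ with $b'\le y$. Apply (F3). ∎

**Lemma 2.2.** *Let $I$ have finite type, and let $J$ be a proper ideal such that $\langle y\rangle=I$ for all $y\in I\setminus J$.*

(a) *We have $a\le y$ for all $a\in J$ and $y\in I\setminus J$.*

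(b) *The map $I\setminus J\to G(I)$ is injective.*

(c) *If $I/J\cong\mathbb N$, then $I\cong J[J,H]$, where $H=\ker(G(J)\to G(I))$. Here $p_0$ may be any element mapping to $1\in\mathbb N$.*

(d) *If the nonzero elements of $I/J$ form a group, then $I\setminus J$ is a group, and it maps isomorphically onto $G(I)$.*

*Proof.* (a) We first note:

$(*)$ If $v\in\langle c\rangle$, there is $c'\le c$ with $\langle c'\rangle=\langle v\rangle$.

To see this, write $v=\sum v_j$ with all $v_j\le c$. Suppose $c=d+d'$ with $d\in\langle v\rangle$. Write $v_j=v'+v''$ with $v'\le d$ and $v''\le d'$. Then $v_j\le d+v''\le c$ and $d+v''\in\langle v\rangle$. Starting from $d=0$ and treating each $v_j$ in turn gives $c'$.

Next we claim: if $J$ has finite type and $c_1,c_2,\dots$ each generate $J$ as an ideal, then every $a\in J$ lies below some $c_1+\dots+c_n$. Use induction on the length of the chain, and let $J'$ be its penultimate ideal. The claim is clear in $J/J'$, so $a\le c_1+\dots+c_n+a'$ with $a'\in J'$. By $(*)$, each $c_j$ with $j>n$ dominates an element generating $J'$. Apply the induction hypothesis to $a'$.

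Finally, $(*)$ gives $y=c_1+y_1$ with $\langle c_1\rangle=J$. Since $y_1\notin J$, we can repeat this indefinitely. The claim gives (a).

(b) This follows from separativity.

(c) Fix $p_0$ mapping to $1$. For $g=b-b'$ with $b,b'\in J$, use (a) to write $p_0=y+b'$, and set $p_g=y+b$. By (b), this is the unique element of $I\setminus J$ with class $p_0+g$ in $G(I)$. We obtain a homomorphism $J[J,H]\to I$ that is the identity on $J$.

By (1), every element of $J[J,H]$ outside $J$ has the form $(m-1)p_0+p_g$ with $m\ge1$. Since $G(I)=\mathbb Zp_0\oplus G(J)/H$, part (b) shows that these elements map bijectively onto $I\setminus J$.

(d) Let $x,y\in I\setminus J$. The image of $x$ in $I/J$ is a sum of two nonzero elements, so refinement gives $x=x'+x''$ with $x',x''\notin J$. Also $y\le x'+a$ for some $a\in J$. By (a), $x''=a+v$ with $v\notin J$. Hence $x\in y+(I\setminus J)$, so $I\setminus J$ is a group. It generates $G(I)$, and it embeds in $G(I)$ by (b). ∎

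## 3. Cells and towers

Fix $k$ and put $\kappa=\max(|k|,\aleph_0)$. Until §8, the letters $K,L$ denote finitely generated purely transcendental extensions of $k$.

A *$K$-category* is an additive, idempotent-complete, $K$-linear category. We write $\mathcal V(\mathcal U)$ for its monoid of isomorphism classes. It is *regular* if it is equivalent to $\operatorname{proj}R$, the category of finitely generated projective modules over a unital regular $K$-algebra $R$. Functors are $K$-linear. For $L\supseteq K$, we also regard an $L$-category as a $K$-category.

### Cells

Write $\operatorname{Fin}(V)=V\otimes V^*$ for the finite-rank endomorphisms of a vector space $V$. Suppose we are given a finite set $S$, infinite-dimensional $K$-spaces $V_s$ for $s\in S$, a unital regular $K$-algebra $B$, and unital homomorphisms
$$\tau_s:B\to\operatorname{End}(V_s)/\operatorname{Fin}(V_s).$$
Define
$$T=\Big\{t=(\sigma(t),(t_s))\in B\times\prod_s\operatorname{End}(V_s):\ t_s\text{ lifts }\tau_s(\sigma(t))\Big\}.$$
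This is an extension of $B$ by $\bigoplus_s\operatorname{Fin}(V_s)$, so it is regular. We call $\operatorname{proj}T$ a *cell*.

A cell contains the generator $P=T$ and objects $W_s$, called *sinks*, given by rank-one idempotents on $V_s$. We have
$$\operatorname{End}(W_s)=K,\qquad\operatorname{Hom}(W_s,P)=V_s,\qquad\operatorname{Hom}(P,W_s)=V_s^*,$$
with the evident compositions. There are no nonzero maps between different sinks. Put $w_s=[W_s]$. To define a functor on a cell, it suffices to define it on the full subcategory formed by $P$ and the sinks.

**The Toeplitz cell $\mathcal T_K(\Lambda)$.** Let $\Lambda\subset K$ be finite, possibly empty. Take $B=K(x)$, $S=\Lambda\times\{+,-\}$, and
$$V_\lambda^+=K[x]_{(x-\lambda)},\qquad V_\lambda^-=K(x)/V_\lambda^+.$$
Let $f$ be a nonzero polynomial with a zero of order $m\geq0$ at $\lambda$. On $V_\lambda^+$ it is injective with $m$-dimensional cokernel. On $V_\lambda^-$ it is surjective with $m$-dimensional kernel. Hence it is invertible modulo finite rank on both spaces, and this defines the maps $\tau_s$.

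**The infinite cell $\mathcal O_K$.** Let $U=K^{(\kappa)}$ and fix a basis vector $u_0$. Put
$$V=\bigcup_{n\ge1}U^{\otimes n},\qquad C_K=\bigcup_{n\ge1}\operatorname{End}(U^{\otimes n}),$$
with inclusions $v\mapsto v\otimes u_0$ and $f\mapsto f\otimes1$. Then $C_K$ is regular and acts on $V$. Every nonzero idempotent matrix acquires rank $\kappa$ at the next stage. Thus $\mathcal V(C_K)=\{0,\infty\}$ and $C_K$ is simple. The cell $\mathcal O_K$ has $B=C_K$ and the single space $V$. Its algebra is the split extension $T=C_K\oplus\operatorname{Fin}(V)$.

**Lemma 3.1.** *We have $\mathcal V(\mathcal T_K(\Lambda))=\mathbb N^S[\mathbb N^S,H_\Lambda]$ with $[P]=p_0$, where $H_\Lambda$ is generated by the elements $w_\lambda^+-w_\lambda^-$. Also $\mathcal V(\mathcal O_K)=\mathbb N[1]_\infty$ with $[P]=z_0$.*

*Proof.* By (F1), the monoid has the ideal $\mathbb N^S$ with quotient $\mathbb N$ or $\{0,\infty\}$, so it has finite type. Since $B$ is simple, each $\tau_s$ is injective. An idempotent matrix with nonzero image over $B$ therefore has infinite rank in every coordinate $s$. Its class dominates every $w_s$, and so generates the whole monoid as an ideal. Thus Lemma 2.2 applies.

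Consider the exact sequence
$$K_1(B)\to\mathbb Z^S\to K_0(T)\to K_0(B).$$
Its first map is the Fredholm index, up to sign. For $B=K(x)$ we have $K_1(B)=K(x)^\times$, so the image is $H_\Lambda$. For $B=C_K$ the extension splits and $K_0(B)=0$, so $K_0(T)=\mathbb Z$, generated by the sink. In this case $[P]=2[P]$, so $[P]$ is the identity of the group in Lemma 2.2(d). ∎

### Attaching a cell

**Lemma 3.2.** *Let $\mathcal U$ be a regular $K$-category, let $\mathcal Q$ be any cell over $K$, and let $A_s$, for $s\in S$, be objects of $\mathcal U$. There is a regular $K$-category $\mathcal U'$ with functors $\mathcal U\to\mathcal U'\leftarrow\mathcal Q$ such that:*

(a) *$\mathcal V(\mathcal U')$ is the pushout of $\mathcal V(\mathcal U)\leftarrow\mathbb N^S\to\mathcal V(\mathcal Q)$, which identifies $[A_s]$ with $w_s$.*

(b) *Any two functors from $\mathcal U$ and $\mathcal Q$ to a $K$-category, under which $A_s$ and $W_s$ have isomorphic images for all $s$, have a common extension to $\mathcal U'$, up to natural isomorphism.*

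*Proof.* If $A_s=0$, delete $s$ by factoring $\operatorname{Fin}(V_s)$ out of $T$. By (F1), this affects neither assertion. So assume all $A_s\ne0$. If $\mathcal U=0$, take $\mathcal U'=\mathcal Q$. Otherwise choose an object $X$ such that every object of $\mathcal U$ is a summand of some $X^n$. Put
$$R_1=\operatorname{End}\Big(P\oplus\bigoplus W_s\Big)\times K,\qquad R_2=K\times\operatorname{End}\Big(\bigoplus A_s\oplus X\Big).$$
Both contain $R_0=K\times K^S\times K$, with minimal idempotents $e_P,e_s,e_X$. Let $R=R_1\sqcup_{R_0}R_2$ and $\mathcal U'=\operatorname{proj}R$.

Part (a) follows from (F4). For (b), the two functors give compatible homomorphisms from $R_1$ and $R_2$ to the endomorphism ring of the direct sum of the images of $P$, the $A_s$ and $X$. These extend to $R$.

It remains to prove that $R$ is regular. Put $\varepsilon=1-e_P$. The ring $R$ is spanned by composable words in the morphisms making up $R_1$ and $R_2$. A subword $W_s\to P\to\dots\to P\to W_{s'}$ is a scalar if $s=s'$, and is zero otherwise. Hence $\varepsilon R\varepsilon$ is a quotient of $\operatorname{End}(\bigoplus A_s\oplus X)$, so it is regular. The ring $R/R\varepsilon R$ is a quotient of $T$, so it is regular too.

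The ideal $R\varepsilon R$ is spanned by elements $r$, $vr$, $r\xi$ and $vr\xi$, where $r\in\varepsilon R\varepsilon$, $v\in V_s$ and $\xi\in V_{s'}^*$. Given finitely many such $v$ and $\xi$, choose an idempotent $f\in\bigoplus\operatorname{Fin}(V_s)$ with $fv=v$ and $\xi f=\xi$. This shows that every element of the ideal lies in a corner $(\varepsilon+f)R(\varepsilon+f)$. Since $f$ is equivalent to a finite direct sum of copies of the $e_s$, this corner is a corner of a matrix ring over $\varepsilon R\varepsilon$. Thus the ideal is regular, and so is $R$. ∎

Put $N=\mathcal V(\mathcal U)$. Attaching an infinite cell along a class $a$ produces the monoid $N[a]_\infty$. Attaching a Toeplitz cell along classes $a_s$ produces
$$N[J,H],\qquad J=\Big\langle\sum_sa_s\Big\rangle,\qquad H=\sum_\lambda\mathbb Z(a_\lambda^+-a_\lambda^-).\tag{2}$$
To check (2), put $a=\sum a_s$ and $w=\sum w_s$. There is an evident map from the pushout to $N[J,H]$. Its inverse sends $p_{b-na}$ to $p_{-nw}+b$, for $b\in J$ and $n\geq0$. This is well defined because an equality in $G(J)$ between elements of $J$ holds in $J$ after adding a multiple of $a$, and because $p_{-nw}+a_\lambda^+=p_{-nw}+a_\lambda^-$. The same computation of the pushout is valid for any monoid $N$.

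### Towers

A *tower* over $K$ is a category $\mathcal U$ together with a sequence
$$0=\mathcal U_0\to\mathcal U_1\to\dots\to\mathcal U_n=\mathcal U,$$
in which each step attaches a Toeplitz cell or an infinite cell. Put $N_i=\mathcal V(\mathcal U_i)$ and $N=N_n$.

Every new relation has a new generator on both sides. Hence $N_{i-1}$ embeds as an ideal in $N_i$, with quotient $\mathbb N$ or $\{0,\infty\}$. So $N$ is countable and of finite type.

For step $i$, let $q_i$ be the class of its object $P$, put $I_i=\langle q_i\rangle$, and let $J_i$ be the ideal generated by the attaching classes. For a Toeplitz step, write $H_i$ for the subgroup in (2) and $p_{i,g}$ for the new generators. We record three properties.

**(T1)** *The monoid $I_i$ is generated by $J_i$ and the new generators of step $i$. Each new generator generates $I_i$ as an ideal. Hence $J_i$ is the largest proper subideal of $I_i$.*

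Indeed, the submonoid so generated is the kernel of the map $N_i\to N_{i-1}/J_i$ that kills the new generators, so it is an ideal. The rest follows from the relations.

**(T2)** *Every ideal of $N$ is the sum of the $I_i$ it contains.*

This holds because the new generators of all the steps together generate $N$.

**(T3)** *For a Toeplitz step, $I_i=J_i[J_i,H_i]$. In particular, $J_i\to G(J_i)/H_i$ extends to $I_i$ by $p_{i,g}\mapsto g$.*

Indeed, $J_i$ is an ideal, so a defining relation of $N_i$ applied to a word in $J_i$ and the $p_{i,g}$ involves only those generators.

**Lemma 3.3.** *Let $e\in N$. There are a set $F$ of Toeplitz steps and a set $Z$ of infinite steps such that, with*
$$z=\sum_{i\in Z}q_i,\qquad J=\langle z\rangle+\sum_{i\in F}J_i,$$
*the following hold.*

(a) *$e\ge z+\sum_{i\in F}p_{i,g_i}$ for some $g_i$. In particular $J\subseteq\langle e\rangle$.*

(b) *If $ma\le e$ for all $m$, then $a\in J$. If $e=2e$, then $e=z$.*

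(c) *The kernel of $G(J)\to G(\langle e\rangle)$ lies in the sum $H$ of the images of the $H_i$, for $i\in F$.*

*Proof.* Let $F\cup Z$ index the maximal ideals among the $I_i$ contained in $\langle e\rangle$. Their sum is $\langle e\rangle$ by (T2). For distinct such indices, $I_i\cap I_j\subseteq J_i\cap J_j$ by (T1).

Write $e=\sum e_i$ with $e_i\in I_i$. If some $e_i$ were in $J_i$, distributivity would give
$$I_i=I_i\cap\Big(J_i+\sum_{j\ne i}I_j\Big)=J_i,$$
which is false. So each $e_i$ dominates a new generator of step $i$. In an infinite step, each $z_m$ dominates $z_0=q_i$. This proves (a).

For $i\in F$, (F2) gives a homomorphism $d_i:\langle e\rangle\to\mathbb N$ that is the quotient map $I_i\to I_i/J_i$ on $I_i$ and is zero on the other $I_j$. The common kernel of the $d_i$ is $J$, and $d_i(e)>0$. If $ma\le e$ for all $m$, then every $d_i(a)$ is zero, so $a\in J$. If $e=2e$, then $F$ is empty. The idempotent elements $e$ and $z$ then generate the same ideal, so $e=e+z=z$. This proves (b).

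By (F2) and (T3), the map $J\to G(J)/H$ extends to $\langle e\rangle=J+\sum_{i\in F}I_i$. This proves (c). ∎

## 4. Enlarging a tower

An *enlargement* of a tower $\mathcal W$ over $K$ is a tower $\mathcal W'$ over a finitely generated purely transcendental extension of $K$, together with a functor $\mathcal W\to\mathcal W'$ that induces an isomorphism of monoids. We then identify the two monoids. Enlargements can be composed.

**Lemma 4.1.** *Let $L=K(\zeta)$ with $\zeta$ transcendental.*

(a) *There is a functor $\mathcal O_K\to\mathcal O_L$ preserving $P$ and the sink.*

(b) *If $\Gamma\subset L$ is finite and $\Gamma\cap K=\Lambda$, there is a functor $\mathcal T_K(\Lambda)\to\mathcal T_L(\Gamma)$ preserving $P$ and the $W_\lambda^\pm$, for $\lambda\in\Lambda$.*

*Proof.* For (a), tensor all spaces and operators with $L$.

For (b), write $V_s^L$ for the spaces of the target cell. Put $V_s=0$ when $s$ lies over $\Gamma\setminus\Lambda$. We claim that
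$$V_s^L=(V_s\otimes_KL)\oplus Y_s,$$
where $Y_s$ carries a unital $L$-linear action $m_s$ of $K(x)$, and multiplication by $x$ differs from $(x\otimes1)\oplus m_s(x)$ by an operator of finite rank. There are three cases.

If $s$ lies over $\gamma\notin K$, then $\gamma$ is transcendental over $K$. So $K(x)\subset L[x]_{(x-\gamma)}$, and we take $Y_s=V_s^L$.

If $s=(\lambda,-)$ with $\lambda\in\Lambda$, both spaces have the basis $(x-\lambda)^{-n}$, $n\geq1$. We take $Y_s=0$.

If $s=(\lambda,+)$ with $\lambda\in\Lambda$, let $Y_s$ consist of the proper fractions in $L(x)$ whose denominator is coprime to every nonzero element of $K[x]$. Partial fractions give the direct sum decomposition, and $xY_s\subseteq Y_s+L$. Identify $Y_s$ with the $L[x]$-module $V_s^L/(V_s\otimes L)$. Each element of this module is killed by a polynomial coprime to all nonzero elements of $K[x]$. Those elements therefore act invertibly, which defines $m_s$. This proves the claim.

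Define the functor by
$$t\mapsto\big(\sigma(t),\,((t_s\otimes1)\oplus m_s(\sigma(t)))_s\big),\qquad v\mapsto v\otimes1,\qquad\xi\mapsto(\xi\otimes1)\oplus0.$$
Modulo finite rank, the $s$-component of the image of $t$ depends only on $\sigma(t)$. It defines a $K$-algebra homomorphism on $K(x)$ that agrees with the target's $\tau_s$ on $x$, and hence everywhere. So the image of $t$ lies in the target algebra. The formulas clearly preserve composition. ∎

**Lemma 4.2.** *Let $\mathcal W$ be a tower over $K$, let $\Lambda\subset K$ be finite, and put $L=K(\zeta)$. For each Toeplitz step $i$ and each $\lambda\in\Lambda$, choose $b_{i\lambda}^\pm\in J_i$ with $b_{i\lambda}^+-b_{i\lambda}^-\in H_i$. Then $\mathcal W$ has an enlargement $\mathcal W'$ over $L$ built as follows.*

- *Each $\mathcal O_K$ is replaced by $\mathcal O_L$.*
- *Each $\mathcal T_K(\Lambda_i)$ is replaced by $\mathcal T_L(\Lambda_i\cup(\zeta+\Lambda))$.*
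- *The old sinks are attached along the same classes as before, and $W^\pm_{\zeta+\lambda}$ is attached along $b^\pm_{i\lambda}$.*

*The identification of monoids preserves the new generators of every step.*

*Proof.* Suppose $\mathcal W_{i-1}\to\mathcal W'_{i-1}$ has been constructed. Attach the next cell as stated. Lemmas 4.1 and 3.2(b) give a functor $\mathcal W_i\to\mathcal W'_i$. The additional sinks change neither $J_i$ nor $H_i$, so the two monoids have the same presentation. The induced map fixes $N_{i-1}$ and $q_i$. It is the identity by Lemma 2.1. ∎

## 5. The lifting theorem

Fix a finite set $\Lambda\subset K$ and a $K$-category $\mathcal W$. A *family* is a tuple $a=(a_\lambda^\pm)_{\lambda\in\Lambda}$ in $\mathcal V(\mathcal W)$. It is *balanced* if $a_\lambda^+=a_\lambda^-$ for all $\lambda$. An element $e\in\mathcal V(\mathcal W)$ *carries* $a$ if there is a functor $\mathcal T_K(\Lambda)\to\mathcal W$ with $[P]\mapsto e$ and $w_s\mapsto a_s$.

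Put $V_\lambda=V_\lambda^+\oplus V_\lambda^-$, and let $t_\lambda$ denote the diagonal action of $t\in T$ on it. Representing $V_\lambda^-$ by principal parts identifies $V_\lambda$ with $K(x)$. Multiplication by $x$ on $K(x)$ then differs from the diagonal action by an operator of rank one. So multiplication gives a unital homomorphism $m:K(x)\to\operatorname{End}(V_\lambda)$ with
$$u_t:=m(\sigma(t))-t_\lambda\in\operatorname{Fin}(V_\lambda)\qquad(t\in T).\tag{3}$$

**Lemma 5.1.**

(a) *If $e$ carries $a$ and $e'$ carries $a'$, then $e+e'$ carries $a+a'$.*

(b) *If $\mathcal W$ is linear over $K(\zeta)$, then every $e$ carries $0$.*

(c) *If $e$ carries $a+c$ and $c$ is balanced, then $e$ carries $a$.*

(d) *For each $n\geq0$, a Toeplitz cell has an endofunctor that fixes the sinks and sends $[P]$ to $p_{-nw}$, where $w=\sum_sw_s$.*

(e) *If $\mathcal Q$ is a Toeplitz cell or an infinite cell over $K$, there is a functor $\mathcal Q\to\mathcal O_K$ sending $P$ and every sink to $P$.*

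*Proof.* (a) Take the direct sum of the two functors.

(b) Kill the sinks, and let $K(x)$ act by $x\mapsto\zeta$.

(c) We may treat one $\lambda$ at a time. Let $\Theta$ be a functor with $\Theta(P)=E$ and $\Theta(W_\lambda^\pm)=A^\pm\oplus A'$. Let $i_\pm$ and $r_\pm$ be the inclusions and projections for $A'$. For $v=(v^+,v^-)\in V_\lambda$ and $\xi=(\xi^+,\xi^-)\in V_\lambda^*$, put
$$\alpha(v)=\Theta(v^+)i_++\Theta(v^-)i_-,\qquad\beta(\xi)=r_+\Theta(\xi^+)+r_-\Theta(\xi^-).$$
Then $\beta(\xi)\alpha(v)=\xi(v)1_{A'}$. Hence $\rho(v\otimes\xi)=\alpha(v)\beta(\xi)$ defines a homomorphism $\rho:\operatorname{Fin}(V_\lambda)\to\operatorname{End}(E)$. It satisfies
$$\Theta(t)\rho(u)=\rho(t_\lambda u),\qquad\rho(u)\Theta(t)=\rho(ut_\lambda).$$
Set $\Theta'(t)=\Theta(t)+\rho(u_t)$. By (3), we have $u_1=0$ and
$$u_{tt'}=t_\lambda u_{t'}+u_tt'_\lambda+u_tu_{t'}.$$
So $\Theta'$ is a unital homomorphism $T\to\operatorname{End}(E)$.

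Put $\Theta'(W_\lambda^\pm)=A^\pm$. For $v\in V_\lambda^\pm$, let $\Theta'(v)$ be the restriction of $\Theta(v)$ to $A^\pm$. For $\xi\in(V_\lambda^\pm)^*$, let $\Theta'(\xi)$ be $\Theta(\xi)$ followed by projection onto $A^\pm$. At the other sinks, keep $\Theta$.

At every sink we have $\rho(u)\Theta'(v)=0$ and $\Theta'(\xi)\rho(u)=0$. Thus the compositions $tv$ and $\xi t$ are preserved, and clearly so are the compositions $\xi v$. If $t=v\otimes\xi$ at $(\lambda,\pm)$, then $u_t=-t_\lambda$, so
$$\Theta'(t)=\Theta(v)(1-i_\pm r_\pm)\Theta(\xi)=\Theta'(v)\Theta'(\xi).$$
If $t=v\otimes\xi$ at another sink, then $u_t=0$. Hence $\Theta'$ is the required functor.

(d) Choose $j_s,r_s\in\operatorname{End}(V_s)$ with $r_sj_s=1$, taking $j_s=(x-\lambda)^n$ on $V_\lambda^+$ and $r_s=(x-\lambda)^n$ on $V_\lambda^-$. Then $1-j_sr_s$ has rank $n$. Modulo finite rank, $j_s$ and $r_s$ are mutually inverse elements of the field $\tau_s(K(x))$. Therefore
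$$t\mapsto(\sigma(t),(j_st_sr_s)),\qquad v\mapsto j_sv,\qquad\xi\mapsto\xi r_s$$
defines an endofunctor fixing the sinks. It sends $P$ to a summand whose complement has class $nw$. That summand has class $p_{-nw}$ by Lemma 2.2(b).

(e) Represent $\mathcal Q$ in vector spaces by $W_s\mapsto K$ and $P\mapsto\bigoplus V_s$. If $S$ is empty, use $P\mapsto K(x)$. After tensoring with $U$, all these spaces have dimension $\kappa$ and can be identified with $U$. Now use the unital inclusions $\operatorname{End}(U)\subset C_K\subset\operatorname{End}_{\mathcal O_K}(P)$. ∎

**Proposition 5.2.** *Let $\mathcal W$ be a tower over $K$, and let $\mathcal Q$ be a Toeplitz cell or an infinite cell over $K$. Every homomorphism $\varphi:\mathcal V(\mathcal Q)\to\mathcal V(\mathcal W)$ is induced by a functor from $\mathcal Q$ to an enlargement of $\mathcal W$.*

*Proof.* Put $e=\varphi([P])$ and $a_s=\varphi(w_s)$. By Lemma 2.1, it suffices to find a functor with these values on $P$ and the sinks. Apply Lemma 3.3 to $e$ to obtain $F$, $Z$, $z$ and $J$.

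Apply Lemma 5.1(e) at each step in $Z$ and take the direct sum. This gives a functor
$$\Theta:\mathcal Q\to\mathcal W,\qquad[P]\mapsto z,\qquad w_s\mapsto z\ \text{ for all }s.\tag{4}$$

*Case 1: $\mathcal Q=\mathcal O_K$.* Here $e=2e$, so $e=z$. The class $a$ assigned to the sink $W$ satisfies $a\le z$. Choose an idempotent $f\in\operatorname{End}(\Theta(W))$ of class $a$. Using $T=C_K\oplus\operatorname{Fin}(V)$, define
$$c+\sum v\otimes\xi\mapsto\Theta(c)+\sum\Theta(v)f\Theta(\xi),\qquad v\mapsto\Theta(v)f,\qquad\xi\mapsto f\Theta(\xi).$$
This is a functor sending $P$ to $\Theta(P)$ and $W$ to the image of $f$, as required.

*Case 2: $\mathcal Q=\mathcal T_K(\Lambda)$.* All multiples of $a_s$ lie below $e$, so $a_s\in J$. Also $e+a_\lambda^+=e+a_\lambda^-$. By Lemma 3.3(c), there are $b_{i\lambda}^\pm\in J_i$, for $i\in F$, such that $b_{i\lambda}^+-b_{i\lambda}^-\in H_i$ and
$$a_\lambda^+-a_\lambda^-=\sum_{i\in F}(b_{i\lambda}^+-b_{i\lambda}^-)\quad\text{in }G(J).$$
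Choose $v_\lambda\in J$ with
$$a_\lambda^++\sum_ib_{i\lambda}^-+v_\lambda=a_\lambda^-+\sum_ib_{i\lambda}^++v_\lambda.$$
Define balanced families by $c_\lambda^\pm=\sum_ib_{i\lambda}^-+v_\lambda$ and $d_\lambda^\pm=a_\lambda^-+v_\lambda$. Then
$$a+c=\sum_{i\in F}b_i+d.\tag{5}$$

The family $d$ is a sum of balanced families with entries in $\langle z\rangle$ and in the $J_i$. Absorb the latter into the $b_i$, which preserves the conditions on the $b_i$. The entries of $d$ now lie below $z$, because $z=2z$. Adding a balanced family to both sides of (5), we may assume that every entry of $d$ equals $z$. By (4), $z$ then carries $d$.

Form the enlargement $\mathcal W'$ of Lemma 4.2, with $b_i=0$ for $i\notin F$. Translating the variable by $\zeta$ identifies its cell $\mathcal T_L(\Lambda_i\cup(\zeta+\Lambda))$ with $\mathcal T_L((\Lambda_i-\zeta)\cup\Lambda)$. The latter index set meets $K$ exactly in $\Lambda$. Lemma 4.1(b) therefore gives a functor from $\mathcal T_K(\Lambda)$ to this cell, with $P\mapsto P$ and $W_\lambda^\pm\mapsto W_{\zeta+\lambda}^\pm$.

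Compose this functor with the endofunctor of Lemma 5.1(d), and then map to $\mathcal W'$. We find that $p_{i,-nh_i}$ carries $b_i$ for every $n$, where $h_i$ is the sum of all attaching classes at step $i$ of $\mathcal W'$. Since $\langle h_i\rangle=J_i$, we have $p_{i,-nh_i}\le p_{i,g_i}$ for large $n$. By Lemma 3.3(a),
$$e=z+\sum_{i\in F}p_{i,-nh_i}+e'$$
for some $n$ and $e'$. In $\mathcal W'$, the element $e'$ carries $0$ by Lemma 5.1(b). So $e$ carries $d+\sum b_i=a+c$ by Lemma 5.1(a). It carries $a$ by Lemma 5.1(c). ∎

**Theorem 5.3.** *Let $\mathcal U$ and $\mathcal W$ be towers over $K$. Every homomorphism $\varphi:\mathcal V(\mathcal U)\to\mathcal V(\mathcal W)$ is induced by a functor from $\mathcal U$ to an enlargement of $\mathcal W$.*

*Proof.* Suppose that the restriction of $\varphi$ is induced by a functor $\mathcal U_{i-1}\to\mathcal W'$, where $\mathcal W'$ is an enlargement over $L$. Let $\mathcal Q_K$ be the next cell of $\mathcal U$, and let $\mathcal Q_L$ be the same cell over $L$. Repeated use of Lemma 4.1 gives a functor $\mathcal Q_K\to\mathcal Q_L$. It identifies the monoids, by Lemmas 3.1 and 2.1.

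Apply Proposition 5.2 over $L$. We obtain a further enlargement $\mathcal W''$ and a functor $\mathcal Q_K\to\mathcal W''$ inducing $\varphi$ on the monoid of the cell. By Lemma 3.2, the functors on $\mathcal U_{i-1}$ and $\mathcal Q_K$ extend to $\mathcal U_i$, and the extension induces $\varphi$. ∎

## 6. Proof of Theorem A

**Proposition 6.1.** *Let $K$ be infinite. Every monoid of finite type is a retract of $\mathcal V(\mathcal U)$ for some tower $\mathcal U$ over $K$.*

*Proof.* Let $\mathfrak R$ be the class of such retracts. It is closed under pushout with the monoid of a Toeplitz or infinite cell along any map $\mathbb N^S\to N$. Indeed, attach the cell along the composite of this map with the section. The section and the retraction then extend to the pushouts.

Thus $N\in\mathfrak R$ implies $N[a]_\infty\in\mathfrak R$. It also implies $N[J,H]\in\mathfrak R$ whenever $J=\langle c\rangle$ and $H$ is finitely generated. For this, use (2), with one pair $(a_\lambda^+,a_\lambda^-)$ for each generator of $H$ and one further pair $(c,c)$.

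Let $N\ne0$ have finite type, and let $N'$ be the penultimate ideal of its chain. By induction, $N'\in\mathfrak R$. Choose an ideal $I$ minimal among those not contained in $N'$, and put $J=I\cap N'$. Then $N=N'+I$ is the pushout of $N'$ and $I$ over $J$, by (F2). Also $I/J\cong N/N'$, and minimality of $I$ shows that Lemma 2.2 applies.

If $I/J\cong\mathbb N$, then $N\cong N'[J,H]$ by Lemma 2.2(c). The group $H$ is finitely generated, so $N\in\mathfrak R$.

Otherwise $\Delta=I\setminus J\cong G(I)$ is a finitely generated group. Choose $r$ generators of $\Delta$ and put
$$N^{(1)}=N'\times\mathbb N^r,\qquad J^{(1)}=J\times\mathbb N^r.$$
Then $N^{(1)}\in\mathfrak R$, by attaching $r$ cells with $\Lambda=\emptyset$. Define $N^{(1)}\to N$ by including $N'$ and sending the basis of $\mathbb N^r$ to the chosen generators. This induces a surjection $G(J^{(1)})\to G(I)=\Delta$. Let $H$ be its kernel, and identify $G(J^{(1)})/H$ with $\Delta$. Then
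$$N^{(2)}=\big(N^{(1)}[J^{(1)},H]\big)[p_0]_\infty\in\mathfrak R.$$
Extend $N^{(1)}\to N$ to $\pi:N^{(2)}\to N$ by sending $p_g$ to $g\in\Delta$ and every $z_n$ to the identity of $\Delta$.

Define $\iota$ to be the inclusion on $N'$, and put $\iota(g)=z_{-1}+p_g$ for $g\in\Delta$. By (1),
$$\iota(g)+\iota(h)=z_{-2}+p_0+p_{g+h}=\iota(g+h).$$
Also $\iota(g)+b=\iota(g+b)$ for $b\in J$. So $\iota$ is a homomorphism on $I$, and it extends to $N$ by (F2). Finally, $\pi\iota=\mathrm{id}_N$. ∎

*Proof of Theorem A.* Monoids of finite type are countable, by Proposition 6.1. Since $M$ is countable, a diagonal choice from the given direct system writes $M$ as the limit of a sequence $f_n:M_n\to M_{n+1}$ of monoids of finite type.

We construct towers $\mathcal U^n$ over fields $K_n$, with maps
$$M_n\xrightarrow{\ \iota_n\ }\mathcal V(\mathcal U^n)\xrightarrow{\ \pi_n\ }M_n,\qquad\pi_n\iota_n=\mathrm{id}.$$
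Start with $K_1=k(\zeta)$ and Proposition 6.1. Given $\mathcal U^n$, choose a tower over $K_n$ whose monoid has $M_{n+1}$ as a retract. By Theorem 5.3, this tower has an enlargement $\mathcal U^{n+1}$ with a functor $\Phi_n:\mathcal U^n\to\mathcal U^{n+1}$ inducing $\iota_{n+1}f_n\pi_n$. The two sequences of monoids interleave, so
$$\varinjlim\mathcal V(\mathcal U^n)\cong M.$$

Choose objects $X_n\in\mathcal U^n$ such that $[X_n]$ is an order-unit and $\Phi_n(X_n)$ is a summand of $X_{n+1}$. Then $R=\varinjlim\operatorname{End}(X_n)$ is a regular $k$-algebra. Since $\mathcal V$ commutes with direct limits, $\mathcal V(R)\cong M$.

If an order-unit $u$ is given, discard finitely many terms so that some $X_1$ represents $u$. Put $X_{n+1}=\Phi_n(X_n)$. The limit $R$ is now unital, and
$$\mathcal V(R)\cong\varinjlim\langle[X_n]\rangle=\langle u\rangle=M,\qquad[R]\mapsto u.\qquad∎$$

## 7. Proof of Theorem B

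Throughout this section $K=k(\zeta)$, a countably infinite field.

**Step 1: approximating the group.** By [EHS], $D=\varinjlim(\mathbb Z^{r_n},A_n)$ as an ordered group. Since $D$ is simple and noncyclic, we may telescope so that all entries of every matrix $A_n$ are at least $2$.

Lift the maps $\mathbb Z^{r_n}\to D$ to maps $\ell_n:\mathbb Z^{r_n}\to G$. Choose increasing finitely generated subgroups $\Delta_n$ with union $\ker\pi$, such that $\Delta_{n+1}$ contains the image of $\ell_n-\ell_{n+1}A_n$. Then $G$ is the limit of the groups $G_n=\mathbb Z^{r_n}\oplus\Delta_n$ under
$$(y,\delta)\mapsto\big(A_ny,\ \delta+(\ell_n-\ell_{n+1}A_n)y\big).$$
Moreover, $G^+$ is the limit of the monoids $M_n=\{0\}\cup(\mathbb Z_{>0}^{r_n}\times\Delta_n)$. We may assume that $u$ is represented by compatible elements $u_n\in M_n$.

For each $n$, choose a surjection $\mathbb Z^s\to\Delta_n\oplus\mathbb Z$ under which every basis vector has last coordinate $1$. Let $H$ be its kernel. Build a tower $\mathcal U^n$ by first attaching $s$ cells with $\Lambda=\emptyset$, and then $r_n$ Toeplitz cells, each with data $(\mathbb N^s,H)$ as in (2). Write $N^n=\mathcal V(\mathcal U^n)$. The presentation gives
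$$G(N^n)=\mathbb Z^{r_n}\oplus\Delta_n\oplus\mathbb Z=G_n\oplus\mathbb Z.$$

Call an element of $N^n$ *full* if its first $r_n$ coordinates are positive. Full elements are order-units. By separativity, they correspond bijectively to $\mathbb Z_{>0}^{r_n}\times\Delta_n\times\mathbb Z$. We can therefore regard $M_n$ as a submonoid of $N^n$, consisting of $0$ and the full elements with last coordinate zero.

**Step 2: asymptotic functors.** Let $\mathcal W$ be the category of sequences of objects of the $\mathcal U^m$, where two sequences of morphisms are identified if they are eventually equal. Then $\mathcal V(\mathcal W)$ is $\prod_mN^m$ modulo eventual equality, which is separative.

Choose distinct elements $\mu_m\in K$. Every nonzero polynomial is nonzero at $\mu_m$ for large $m$. So, as in Lemma 5.1(b), the assignment $x\mapsto(\mu_m)$ shows that every element of $\mathcal V(\mathcal W)$ carries $0$.

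Fix $n$. For $m>n$, map $G_n\oplus\mathbb Z$ to $G_m$ by the connecting map on $G_n$ and by $1\mapsto((1,\dots,1),0)$ on $\mathbb Z$. A nonzero element of $N^n$ has nonnegative first $r_n$ coordinates. Either one of these is positive, or they all vanish and the last coordinate is positive. In both cases its image lies in $M_m\setminus\{0\}$ for large $m$. This defines a homomorphism $\varphi:N^n\to\mathcal V(\mathcal W)$.

*Claim: $\varphi$ is induced by a functor $\mathcal U^n\to\mathcal W$.*

By Lemmas 3.2 and 2.1, it suffices to show, at each step $i$, that $e=\varphi(q_i)$ carries the image $a$ of the attaching family. The two attaching classes at each $\lambda$ agree in $G(N^n)$, so $a$ is balanced. Also $e$ dominates every multiple of $\sum_\lambda a_\lambda^+$. Hence there are integers $\nu_m\to\infty$ with
$$e_m\ge\nu_m\sum_\lambda(a_\lambda^+)_m$$
for large $m$.

By Lemma 5.1(a), it is enough to treat one $\lambda$, killing the other sinks. Tensoring with objects of class $(a_\lambda^+)_m$ then reduces the problem to the following. We need a functor from $\mathcal T_K(\{\lambda\})$ to sequences of finite-dimensional spaces that sends $P$ to $(K^{\nu_m})_m$ and both sinks to the constant sequence $\underline K$.

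Put $E_m=K[x]/(x-\mu_m)^{\nu_m}$ and $E=(E_m)$. Every $v\in K(x)$ has an image $v_m\in E_m$ for large $m$. So $K(x)$ acts on $E$, and each $v$ defines a morphism $\hat v:\underline K\to E$.

Let $\xi\in K(x)^*$. Since $K$ is countable, $K(x)$ is an increasing union of finite-dimensional subspaces $F_j$. Each $F_j$ injects into $E_m$ for large $m$, since its elements have a common denominator and numerators of bounded degree. Choose $j(m)\to\infty$ slowly, and extend $\xi|_{F_{j(m)}}$ to a functional on $E_m$. This gives $\hat\xi:E\to\underline K$ with
$$\hat\xi\hat v=\xi(v)\quad\text{for all }v\in K(x).$$
The pairs $(\xi,\hat\xi)$ with this property form a right $K(x)$-vector space that surjects onto $K(x)^*$. We can therefore choose $\xi\mapsto\hat\xi$ to be $K(x)$-linear.

Now $f+\sum v\otimes\xi\mapsto f+\sum\hat v\hat\xi$ is a homomorphism
$$K(x)\oplus\operatorname{Fin}(K(x))\to\operatorname{End}(E).$$
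By (3), the map $t\mapsto t_\lambda$ takes $T$ into its domain. Regard $V_\lambda^\pm$ and their duals as summands of $K(x)$ and $K(x)^*$. Together with $v\mapsto\hat v$ and $\xi\mapsto\hat\xi$, this gives the required functor and proves the claim.

**Step 3: passing to a limit.** Let $R_n$ be the endomorphism algebra of an object of class $u_n$. Then $R_n$ is regular and $\mathcal V(R_n)=N^n$. The claim gives a unital $K$-algebra homomorphism
$$R_n\to\prod_mR_m\Big/\bigoplus_mR_m.$$
Lift it to maps of sets $\psi_{n,m}:R_n\to R_m$. Any fixed algebraic relation is preserved by $\psi_{n,m}$ for large $m$.

Call an idempotent matrix over $R_n$ *good* if its class lies in $M_n$. Any fixed idempotent matrix is sent to a good idempotent for large $m$. If it was already good, its class is eventually sent by the connecting map $M_n\to M_m$.

Enumerate $k$ and $G^+$. We choose increasing integers $n_j$ and $h_j$, and finite sets $Y_j\subset R_{n_j}$ containing $0$ and $1$. Given these at stage $j$, take $n_{j+1}$ so large that $\psi_j=\psi_{n_j,n_{j+1}}$ has the following properties.

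- It fixes the scalars in $Y_j$.
- It preserves all relations $A+B=C$ and $AB=C$ among matrices of size at most $h_j$ with entries in $Y_j$.
- It sends every idempotent among these matrices to a good idempotent, respecting the connecting map on those that are already good.

Then choose a finite set $Y_{j+1}$ containing:

- $\psi_j(Y_j)$, all sums and products of two of its elements, a quasi-inverse of each of its elements, and the first $j$ scalars;
- the entries of an equivalence between any two of the good idempotents just obtained that have the same class;
- the entries of a good idempotent representing each of the first $j$ elements of $G^+$ that comes from $M_{n_{j+1}}$.

Take $h_{j+1}>h_j$ at least as large as the sizes of all these matrices.

Let $R$ be the direct limit of the sets $Y_j$. Sums and products are defined at the next stage and are preserved from then on. Any finite computation takes place in a single $R_{n_j}$. Hence $R$ is a unital regular $k$-algebra.

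Every idempotent matrix over $R$ is represented, at all late stages, by good idempotents with compatible classes. This defines a homomorphism $\mathcal V(R)\to G^+$ with $[R]\mapsto u$. It is injective by the second requirement on $Y_{j+1}$ and surjective by the third. Since $G^+$ is simple and cancellative, $R$ is simple and unit-regular [G, Theorem 4.5]. ∎

## 8. Proof of Theorem C

Lemmas 3.1 and 3.2 hold over any field $K$ and for any infinite $\kappa$, with the same proofs.

Write $G=\mathbb Z^{(S)}/H$ with $S\ne\emptyset$, where $S$ may be infinite. Choose a field $K\supseteq k$ large enough that $H$ has generators $h_\lambda$ indexed by a subset of $K$. For $s\in S$, let $V_s$ be the direct sum of $K(x)$ and, for each $\lambda$, of $|h_\lambda(s)|$ copies of $V_\lambda^+$ or $V_\lambda^-$, according to the sign of $h_\lambda(s)$.

Every nonzero polynomial has finite-dimensional kernel and cokernel on $\bigoplus_sV_s$. So $K(x)$ embeds in the algebra of $S$-graded operators on this space modulo those of finite rank. Its preimage $T$ is an extension of $K(x)$ by $\bigoplus_s\operatorname{Fin}(V_s)$, and is therefore regular. The index map $K(x)^\times\to\mathbb Z^{(S)}$ has image $H$. Hence
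$$K_0(T)=G\oplus\mathbb Z[T].$$

For an infinite-dimensional space $V$, the cell with $B=\operatorname{End}(V)/\operatorname{Fin}(V)$ has algebra $\operatorname{End}(V)$, whose $K_0$ is zero. Attach this cell to $\operatorname{proj}T$ along $T$. The Grothendieck group preserves pushouts, so we obtain a regular category $\mathcal U^0$ with $K_0=G$.

Given $\mathcal U^n=\operatorname{proj}R_n$, form $\mathcal U^{n+1}$ by attaching an infinite cell, with $\kappa\ge\dim_KR_n$, along $R_n$. This does not change $K_0$, because $K_0(\mathcal O_K)=\mathbb Z$ is generated by the sink. The new object $P$ is a nonzero generator with $P\cong P\oplus P$. So every object of $\mathcal U^{n+1}$ is a summand of $P$, and every element of $K_0$ is the class of a nonzero object.

A unital embedding $R_n\to\operatorname{End}(U)\subset C_K$ gives a second functor
$$\mathcal U^n\to\operatorname{proj}C_K\to\mathcal U^{n+1}.$$
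It is zero on $K_0$, and $1_P$ factors through the image of every nonzero morphism. Let $\Phi_n$ be its direct sum with the canonical functor. Then $\Phi_n$ induces the identity of $G$.

Choose a nonzero object $X_1\in\mathcal U^1$ of class $u$. Put $X_{n+1}=\Phi_n(X_n)$ and $R=\varinjlim\operatorname{End}(X_n)$. For $n\ge2$, the object $X_n$ has $P$ as a summand and so is a generator. Thus $R$ is a unital regular $k$-algebra, it is not a division ring, and $(K_0(R),[R])\cong(G,u)$.

If $0\ne a\in\operatorname{End}(X_n)$, then $1_P$ factors through $\Phi_n(a)$, and hence so does $1_{X_{n+1}}$. So every nonzero $a\in R$ satisfies $xay=1$ for some $x,y\in R$. By [AGP, Theorem 1.6], a simple ring with this property that is not a division ring is purely infinite. ∎
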